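\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\mathrm{d}}
\newcommand{\oD}{\overline D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title[Counting geodesics without curvature bounds]{Counting geodesics in convex domains\\ without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C22, 53C23, 53C60, 58E10, 20F69}
\keywords{Geodesics, convex domains, Finsler manifolds, loop spaces, approximate groups}

\begin{document}

\begin{abstract}
Let $D$ be a closed simply connected Riemannian manifold or, more generally, a simply connected, relatively compact, convex domain of a Finsler manifold. The number of geodesics of bounded length between two non-conjugate points is estimated from below in terms of the homology of the loop space and of the diameter $d$, with no assumption on curvature or volume. It follows that the $j$-th geodesic has length at most $Cj^{1/b}d$ for every positive $b<\varrho$, where $\varrho$ is the rank of the odd homotopy of $D$ (infinite in the rationally hyperbolic case). The constant $C$ depends only on $b$, the dimension and the reversibility, and the threshold $\varrho$ is optimal. The proof applies the structure theory of approximate groups to a local group of short loops.
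\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Since the work of Morse, the geodesics joining two points have been found through the topology of a space of paths. On a closed Riemannian manifold there are always infinitely many of them, by a theorem of Serre \cite{serre}. In the presence of a boundary the appropriate hypothesis is convexity. Bartolo, Caponio, Germinario and S\'anchez \cite{bcgs} proved that the usual notions of convexity for the boundary of a domain $D$ agree in every Finsler manifold. They also proved that, if $\oD$ is compact and non-contractible and has convex boundary, then any two points $p,q\in D$ are joined by infinitely many geodesics in $D$. Such results leave open how long these geodesics are.

Let $\ell_1\leq\ell_2\leq\cdots$ be the lengths of the geodesics from $p$ to $q$, and let $N(t)$ be the number of those of length at most $t$. As in Serre's theorem, geodesics are counted as unit speed curves. Fix a coefficient field and set
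\[
\beta(x)=\sum_{i\leq x}\dim H_i(\Omega D),
\]
where $\Omega D$ is the based loop space. For closed Riemannian manifolds, estimates of two kinds are known.

Gromov \cite{gr} showed that, if the manifold is simply connected and $p,q$ are not conjugate, then $N(t)\geq\beta(t/C)$ for $t\geq C$. This uses all the homology of the loop space, but $C$ depends on the metric. The proof represents homology classes by short paths, and the lengths which this requires are not controlled by the diameter, even on $S^2$ (Frankel and Katz \cite{fk}, Liokumovich \cite{li}).

Nabutovsky and Rotman \cite{nr} proved that $\ell_j\leq 4nj^2d$ for any two points of any closed $n$-manifold of diameter $d$. This bound holds for all metrics, but it does not improve when the topology is richer. Bounds linear in $j$ have been obtained for surfaces \cite{nr2,ch}, and under a lower curvature bound with constants depending on further geometric data \cite{bcrs}.

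Our purpose is to combine the two kinds of estimates. We show that Gromov's inequality keeps its polynomial order of growth when the diameter is the only geometric datum.

Throughout the paper $(M,F)$ is a $C^\infty$ Finsler manifold of dimension $n$. By a \emph{compact convex domain} we mean a connected open set $D\subset M$ whose closure is a compact smooth manifold with boundary $\partial D$, this boundary being convex or empty. Closed manifolds are thus included. We denote by $d$ the diameter of $\oD$ for its intrinsic distance. The \emph{reversibility} is at most $\lambda$ if $F(-v)\leq\lambda F(v)$ over $\oD$; for Riemannian metrics one takes $\lambda=1$. Two points of $D$ are called \emph{non-conjugate} if they are distinct and are not conjugate along any geodesic in $D$. By Sard's theorem, given $p$, this holds for almost every $q$.

\begin{teo}{\bf [Curvature-free Gromov inequality]}\label{main}
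For all $a>0$, $\eps\in\,]0,1[$ and $\lambda\geq1$ there exists $k_0=k_0(a,\eps,\lambda)$ with the following property. Let $D$ be a simply connected compact convex domain of diameter $d$ and reversibility at most $\lambda$, and let $p,q\in D$ be non-conjugate. Then, for every coefficient field and every real $k\geq k_0$,
\[
N(kd)\ \geq\ \min\big\{k^a,\ \beta(k^{1-\eps})\big\}.
\]
\end{teo}

Here $a$ is arbitrarily large, and $k_0$ depends neither on the manifold nor on its dimension. To turn the inequality into a bound for lengths, recall that $D$ is \emph{rationally elliptic} if $\pi_*(D)\otimes\Q$ has finite dimension, and \emph{rationally hyperbolic} otherwise. Set $\varrho=\dim(\pi_{\rm odd}(D)\otimes\Q)$ in the first case and $\varrho=\infty$ in the second.

\begin{cor}\label{lengths}
Let $D,p,q$ be as in Theorem~\ref{main} and let $0<b<\varrho$. There exists $C=C(n,b,\lambda)$ such that
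\[
N(kd)\geq k^b\quad\text{for all }k\geq C,
\qquad\qquad
\ell_j\leq C\,j^{1/b}\,d\quad\text{for all }j\geq1.
\]
\end{cor}

One has $\varrho\geq2$ whenever the algebra $H^*(D;\Q)$ needs at least two generators \cite{vs}. For all these spaces the factor $j^2$ in \cite{nr} is therefore replaced by $j^{1/2+\eps}$, and for rationally hyperbolic ones by $j^{\eps}$. The threshold $\varrho$ cannot be raised. Indeed, a product of $r$ unit spheres of dimensions at least two has $\varrho=r$, while $N(t)\leq(1+t/\pi)^r$ for generic $p,q$.

For a closed simply connected Riemannian manifold, integration over $q$ and the area formula give the scale invariant inequality
\[
\int_{\{v\in T_pM\,:\,|v|\leq kd\}}|\det \de\exp_p(v)|\,\de v\ \geq\ k^b\,\vol(M)
\]
for every $p$ and every $k\geq C$. In the opposite direction, a count made at one length and for one pair of points restricts the homotopy groups in all degrees:

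\begin{cor}\label{onescale}
For every $a>0$ there exists $k_1=k_1(n,a,\lambda)$ such that, if $D,p,q$ are as in Theorem~\ref{main} and $N(kd)\leq k^a$ for a single $k\geq k_1$, then $D$ is rationally elliptic and $\varrho\leq a$.
\end{cor}

These results are deduced in Section~\ref{s4} from the next dichotomy, which holds for conjugate points too. A geodesic is called \emph{stable} if its Morse index is zero.

\begin{teo}\label{dich}
For all $a>0$, $\eps\in\,]0,1[$ and $\lambda\geq1$ there exists $k_2=k_2(a,\eps,\lambda)$ with the following property. Let $D$ be a simply connected compact convex domain of diameter $d$ and reversibility at most $\lambda$, let $p,q\in D$ and let $k\geq k_2$. Then at least one of the following holds:
\begin{itemize}
\item[(a)] more than $k^a$ stable geodesics of length at most $kd$ join $p$ to $q$;
\item[(b)] for every $i$, each continuous family of paths from $p$ to $q$ in $\oD$, parameterized by a finite complex of dimension at most $i$, is homotopic to a family of paths of length at most $(i+1)k^\eps d$.
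\end{itemize}
\end{teo}

The model for this statement is a dichotomy in \cite{nr}, where the first alternative gives about $k$ geodesics and the second gives lengths of order $(i+1)kd$. The gain in both alternatives comes from group theory. Following the idea of Nabutovsky's effective universal coverings \cite{na}, we identify two short loops when they are homotopic through loops of length at most $R$. This relation is in general not compatible with concatenation. We show in Section~\ref{s3} that it is compatible for a well chosen $R$, provided that there are few stable geodesics. The classes then form a finite \emph{local} group with a doubling property, to which the theorem of Breuillard, Green and Tao \cite{bgt} applies.

That theorem was used by its authors to study fundamental groups, and by Benjamini, Finucane and Tessera \cite{bft} to study finite transitive graphs of large diameter. Our situation differs in that the fundamental group is trivial. The local group has no non-trivial homomorphism to any group, so the local form of the structure theorem is essential. We play its nilpotent structure against this absence of homomorphisms, with the help of the Steinitz rearrangement lemma, and conclude that the local group is itself trivial.

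We also point out what is not proved here. The constants are not effective (a quantitative form of the structure theorem has recently appeared in \cite{quant}; we do not use it). We do not know whether $b=\varrho$ is allowed in Corollary~\ref{lengths} when $\varrho$ is finite, nor whether a uniform exponential bound holds in the hyperbolic case. Finally, the corollary for conjugate points would settle the rational case of a problem of Tanaka on geometrically distinct geodesics, see \cite{cj}.

\section{Preliminaries}\label{s2}

From now on $D$ is a simply connected compact convex domain of reversibility at most $\lambda$, and $p,q\in D$. We denote by $N_0(t)$ the number of stable geodesics from $p$ to $q$ of length at most $t$, including the constant one if $p=q$. All the statements in Section~\ref{s1} are scale invariant, so we normalize $F$ by
\begin{equation}\label{norm}
\lambda d=\tfrac14 .
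\end{equation}
Convexity enters through two facts:
\begin{itemize}
\item[(C1)] a geodesic in $\oD$ with endpoints in $D$ lies in $D$;
\item[(C2)] there exists $\eta\in\,]0,\frac14]$ such that two points of $\oD$ at distance at most $\eta$ in $M$ are joined by a unique minimizing geodesic of $M$, which depends continuously on them and lies in $\oD$.
\end{itemize}
The first is geometric convexity, see \cite[Corollary 1.2]{bcgs}. The second follows from \cite[Lemma 3.5]{bcgs} by compactness, passing to the limit when an endpoint is on $\partial D$. The geodesics in (C2) will be called \emph{short}. We take $\eta$ smaller than the injectivity radius of $M$ at the points of $\oD$.

A \emph{path} is a continuous map $\gamma\colon[0,T]\to\oD$, and $|\gamma|=T\geq0$ is its \emph{duration}. Paths are topologized by convergence of the durations and uniform convergence, after extension by constants. Concatenation is associative and adds durations. We write $\bar\gamma$ for the reversed path and $1$ for the loop at $p$ of duration zero. The space $\Omega(x,y)$ of paths from $x$ to $y$ has the homotopy type of $\Omega D$. We say that $\gamma$ is
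\begin{itemize}
\item \emph{admissible} if it is Lipschitz and $F(\dot\gamma)\leq1$ a.e., so that its length is at most $|\gamma|$;
\item \emph{two-way} if both $\gamma$ and $\bar\gamma$ are admissible.
\end{itemize}
An admissible path becomes two-way when it is slowed down by the factor $\lambda$. By \eqref{norm} we can fix, for each $x\in\oD$, a two-way path $\sigma_x$ from $p$ to $x$ with $|\sigma_x|\leq\frac14$ and $\sigma_p=1$. No continuity in $x$ is required.

Let $\Omega^L(x,y)\subset\Omega(x,y)$ consist of the admissible paths of duration at most $L$. We write $u\sim_Lv$ if $u$ and $v$ lie in the same path component of this space. For admissible paths which can be concatenated, we clearly have
\begin{gather}
u\sim_Lv\ \Longrightarrow\ wuw'\sim_{L+|w|+|w'|}wvw', \label{mult}\\
u\bar u\sim_{2|u|}(\text{path of duration zero})\quad\text{if $u$ is two-way}. \label{inv}
\end{gather}

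An admissible path $\gamma$ with $|\gamma|\leq\eta$ can be \emph{straightened}. Replace $\gamma|_{[0,\theta]}$ by the short geodesic with the same endpoints and duration, let $\theta$ grow to $|\gamma|$, and then reduce the duration until it equals the length. This deformation is continuous in $\gamma$ and takes place among admissible paths of duration at most $|\gamma|$.

We need the following version of standard Morse theory.

\begin{lem}\label{morse}
Let $t>0$.
\begin{itemize}
\item[(i)] For each $\gamma\in\Omega^t(p,q)$ there is a stable geodesic $c$ of length at most $t$ with $\gamma\sim_{t+1/4}c$.
\item[(ii)] If $p,q$ are non-conjugate, the image of $H_*(\Omega^t(p,q))$ in $H_*(\Omega(p,q))$ has dimension at most $N(t)$.
\end{itemize}
\end{lem}

\begin{proof}
We use broken geodesics as in \cite[\S16]{mi}. Take $t'\in\,]t,t+\frac14]$ and an integer $m\geq2$ with $t'/\sqrt m<\eta$. For $x=(x_1,\dots,x_{m-1})\in\oD^{\,m-1}$ put $x_0=p$, $x_m=q$ and
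\[
E(x)=m\sum_{i=1}^m\dist(x_{i-1},x_i)^2 .
\]
The set $X=\{E\leq t'^2\}$ is compact. Near $X$, the function $E$ is the restriction of a $C^1$ function on an open subset of $M^{m-1}$, which is smooth where consecutive vertices differ. By (C2), each $x\in X$ defines continuously a unit speed broken geodesic $c_x$ in $\oD$, of length at most $\sqrt{E(x)}$. For $\gamma\in\Omega^t(p,q)$ the vertices $x_i(\gamma)=\gamma(i|\gamma|/m)$ satisfy $E(x(\gamma))\leq t^2$. By straightening, the map $\gamma\mapsto c_{x(\gamma)}$ is homotopic to the identity of $\Omega^t(p,q)$.

Let us check that the boundary causes no difficulty. Given $x\in X$, parameterize each segment on $[0,1]$, and let $v_i^-,v_i^+$ be the incoming and outgoing velocities at $x_i$. Put $\xi_i=v_i^+-v_i^-$, and let $\mathcal L$ be the fibre derivative of $\frac12F^2$. The first variation formula gives
\[
\de E(x)[\xi]=-2m\sum_i\big(\mathcal L(v_i^+)-\mathcal L(v_i^-)\big)[v_i^+-v_i^-].
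\]
Since $F^2$ is strictly convex on the fibres, this is negative unless $\xi=0$. If $x_i\in\partial D$, then $v_i^+$ and $-v_i^-$ point weakly inwards, because both segments lie in $\oD$; hence so does $\xi_i$. Thus, when $\xi\neq0$, a small perturbation of $\xi$ decreases $E$ and points strictly inwards at every boundary vertex. When $\xi=0$, the curve $c_x$ is a geodesic of length $\sqrt{E(x)}$ with equally spaced vertices, and $x\in D^{m-1}$ by (C1). If this geodesic is non-constant, the Hessian of $E$ is its index form restricted to broken Jacobi fields, and has the same index and nullity as the geodesic.

For (i), minimize $E$ on the component of $\{E<t'^2\}$ containing $x(\gamma)$. This component is open in $\oD^{\,m-1}$, is path connected and meets $\{E\leq t^2\}$ in a compact set. So the minimum is attained. By the above, it corresponds to a geodesic of index zero and length at most $t$.

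For (ii), the critical points are non-degenerate, hence finite in number. Lowering $t'$, we may assume that none has its value in $]t^2,t'^2]$. A partition of unity yields a smooth vector field which is a negative gradient of $E$ near the critical points, decreases $E$ elsewhere, and points strictly inwards at boundary vertices. Its forward flow preserves $X$, so the Morse inequalities give $\dim H_*(X)\leq N(t)$. The inclusion of $\Omega^t(p,q)$ in $\Omega(p,q)$ factors through $X$ up to homotopy, and (ii) follows.
\end{proof}

Let $S$ be the set of two-way loops at $p$ of duration at most $1$. It contains the loop $1$ and is closed under reversal. In Section~\ref{s3}, simple connectivity is used only through the next lemma.

\begin{lem}\label{mono}
Let $\Gamma$ be a group and let $\varphi\colon S\to\Gamma$ satisfy $\varphi(s)\varphi(s')=\varphi(s'')$ whenever $ss'\sim_2s''$. Then $\varphi\equiv1$.
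\end{lem}

\begin{proof}
The hypothesis and \eqref{inv} give $\varphi(1)=1$ and $\varphi(\bar s)=\varphi(s)^{-1}$, and show that $\varphi$ is constant on the classes of $\sim_2$. For a two-way path $\alpha$ from $x$ to $y$ with $|\alpha|\leq\frac12$, set $\psi(\alpha)=\varphi(\sigma_x\alpha\bar\sigma_y)$. Cancelling $\bar\sigma_y\sigma_y$, we get $\psi(\alpha\alpha')=\psi(\alpha)\psi(\alpha')$ if $|\alpha\alpha'|\leq\frac12$. By subdivision, $\psi$ extends to a multiplicative map on all two-way paths, with $\psi(\bar\alpha)=\psi(\alpha)^{-1}$. If $s\in S$ is cut into two halves $\alpha,\alpha'$ at a point $y$, then
\[
\psi(s)=\varphi(\alpha\bar\sigma_y)\varphi(\sigma_y\alpha')=\varphi(s).
\]
By straightening, $\psi(\alpha)=1$ for every two-way loop $\alpha$ with $|\alpha|\leq\eta$, whatever its base point.

Now take a based null-homotopy of $s$ and a fine grid on its parameter square. Join the images of adjacent grid points by two-way paths of duration at most $\eta/4$, using the arcs of $s$ on one side of the square and paths of duration zero on the other three sides. Then $\psi(s)$ is a product of conjugates of the values of $\psi$ on the small quadrilaterals, so $\psi(s)=1$.
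\end{proof}

We end with two results from the literature. A \emph{local group} has an identity, an inversion and a partially defined product satisfying the group axioms where they make sense, see \cite[Appendix B]{bgt}. Ours will be finite, symmetric and cancellative in the terminology of that reference. A \emph{$K$-approximate group} is a finite subset $A=A^{-1}\ni1$ of a local group such that all products of $200$ elements of $A$ are defined and $A^2\subset XA$ for some symmetric $X\subset A^3$ with $\#X\leq K$. Spelling out the notion of coset nilprogression, \cite[Theorem 2.10]{bgt} gives the following.

\begin{teo}[Breuillard, Green, Tao]\label{bgt}
For each $K$ there is $C_K$ with the following property. Given a $K$-approximate group $A$, there exist integers $0\leq r,c\leq C_K$, a finite subgroup $H$, elements $g_1,\dots,g_r$ normalizing $H$ and positive integers $Q_1,\dots,Q_r$ such that:
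\begin{itemize}
\item[(i)] all iterated commutators of degree $c+1$ in $g_1,\dots,g_r$ belong to $H$;
\item[(ii)] the products $wh$, where $h\in H$ and $w$ is a word in $g_1^{\pm1},\dots,g_r^{\pm1}$ having at most $Q_l$ letters $g_l^{\pm1}$ for each $l$, are defined and form a subset $P$ of $A^4$;
\item[(iii)] $\#P\geq\#A/C_K$.
\end{itemize}
\end{teo}

The second is the Steinitz lemma, in the form due to Grinberg and Sevast'yanov \cite{gs}.

\begin{lem}\label{steinitz}
In a real normed space of dimension $r$, any finite family of vectors of norm at most $1$ with zero sum can be ordered so that all partial sums have norm at most $r$.
\end{lem}

\section{Contraction of Short Loops}\label{s3}

This section is devoted to the following statement, in which the constant depends on neither $n$ nor $\lambda$.

\begin{prop}\label{key}
For all $a>0$ and $\eps\in\,]0,1[$ there exists $\kappa_0=\kappa_0(a,\eps)$ such that, if $N_0(\kappa)\leq\kappa^a$ for some $\kappa\geq\kappa_0$, then $s\sim_{\kappa^\eps}1$ for every $s\in S$.
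\end{prop}

Assume that $N_0(\kappa)\leq\kappa^a$ and set
\[
\mu=\lfloor\kappa^{\eps/2}\rfloor,\qquad J=\lfloor a\log_2\kappa\rfloor+1 .
\]
We take $\kappa$ large in terms of $a$ and $\eps$; in particular $J\mu+1\leq\kappa$ and $2J^2\mu\leq\kappa^\eps$. The hypothesis on $N_0$ gives a pigeonhole principle:
\begin{itemize}
\item[(P)] if $0<t\leq\kappa-1$, any family of more than $\kappa^a$ loops in $\Omega^t(p,p)$ has two members $u,v$ with $u\sim_{t+1}v$.
\end{itemize}
Indeed, by Lemma~\ref{morse}(i) there are two members such that $u\sigma_q$ and $v\sigma_q$ are related by $\sim_{t+1/2}$ to the same stable geodesic. It suffices then to append $\bar\sigma_q$ and to use \eqref{mult}, \eqref{inv}.

Denote by $S^m$ the set of concatenations of $m$ elements of $S$. We first find a range of levels in which no new relation among the elements of $S^\mu$ appears.

\begin{lem}\label{window}
There exists $R\in[2\mu,\kappa^\eps]$ such that, for all $u,v\in S^\mu$,
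\begin{equation}\label{win}
u\sim_{R+\mu}v\ \Longrightarrow\ u\sim_Rv .
\end{equation}
\end{lem}

\begin{proof}
Put $R_h=2hJ\mu$ for $0\leq h\leq J$, and suppose that \eqref{win} fails for each of $R_1,\dots,R_J$. Choose $u_h^0,u_h^1\in S^\mu$ which are related by $\sim_{R_h+\mu}$ but not by $\sim_{R_h}$. Consider the loops
\[
u_1^{e_1}u_2^{e_2}\cdots u_J^{e_J},\qquad e\in\{0,1\}^J .
\]
As $2^J>\kappa^a$, by (P) two different indices $e$ give loops related by $\sim_{J\mu+1}$. If $h$ is the last position where these indices differ, the two loops have the form $xu_h^0y$ and $x'u_h^1y$. We change the factors of $x'$ into those of $x$, one at a time. By \eqref{mult}, each change can be made at level $R_{h-1}+J\mu$. Hence
\[
xu_h^0y\sim_Lxu_h^1y,\qquad L=R_{h-1}+J\mu+1 .
\]
Multiplication by $\bar x$ on the left and by $\bar y$ on the right raises the level to at most $L+(J-1)\mu\leq R_h$. Moreover $\bar xx$ and $y\bar y$ can be cancelled at level $2J\mu\leq R_h$. Therefore $u_h^0\sim_{R_h}u_h^1$, against our choice.
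\end{proof}

Fix such an $R$. Write $[u]$ for the class of $u$ under $\sim_R$, and set
\[
B_m=\{[u]\mid u\in S^m\},\qquad m\leq\mu .
\]
These sets increase with $m$, and $\#B_\mu\leq\kappa^a$ by (P). For $u,v\in S^{\lfloor\mu/2\rfloor}$ put $[u][v]=[uv]$. This is well defined: if $u\sim_Ru'$ and $v\sim_Rv'$, with $u',v'$ in the same set, then $uv\sim_{R+\mu}u'v'$ by \eqref{mult}, and \eqref{win} applies. The product is associative on $B_{\lfloor\mu/4\rfloor}$, and there $[\bar u]$ is the unique inverse of $[u]$, by \eqref{inv}. So products whose total word length is at most $\mu/4$ can be manipulated as in a group.

\begin{lem}\label{approx}
Let $K=2\cdot5^{20a/\eps}$. If $\kappa$ is large, there is an integer $m\in[\mu^{1/4},\mu^{1/2}]$ such that $A=B_{2m}$ is a $K$-approximate group.
\end{lem}

\begin{proof}
Set $m_h=5^h\lceil\mu^{1/4}\rceil$ and $h_0=\lfloor\frac15\log_5\mu\rfloor$. For large $\kappa$ we have $m_{h_0}\leq\mu^{1/2}$ and $h_0\geq\frac{\eps}{20}\log_5\kappa$. The product of the ratios $\#B_{m_{h+1}}/\#B_{m_h}$, $0\leq h<h_0$, is at most $\kappa^a$. Hence $\#B_{5m}\leq\frac K2\,\#B_m$ for some $m=m_h$.

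As ambient local group take $B_{400m}$, the product of two elements being declared defined when it belongs to $B_{400m}$. Since $\mu/m$ is large, this is a symmetric cancellative local group, in which all products of $200$ elements of $A$ are defined. Let $X\subset B_{4m}$ be maximal such that the sets $xB_m$, $x\in X$, are disjoint. They lie in $B_{5m}$, so $\#X\leq K/2$. Maximality gives $A^2=B_{4m}\subset XB_mB_m^{-1}=XA$. Thus $X\cup X^{-1}$ is the required symmetric set.
\end{proof}

It is convenient to continue in a genuine group, obtained as an ultraproduct. \emph{Suppose, for the rest of this section, that Proposition~\ref{key} is false for some $a,\eps$.} Take a sequence of counterexamples with $\kappa\to\infty$. To each of them apply Lemmas~\ref{window}, \ref{approx} and Theorem~\ref{bgt}. Passing to a subsequence, we may assume that $r$ and $c$ are constant.

Fix a non-principal ultrafilter. From now on $B_1,A,H,P,g_l,Q_l$ denote the ultraproducts of the corresponding objects; in particular $Q_l$ belongs to the ultrapower ${}^*\Z$ of $\Z$. Sets, maps and sequences which are ultraproducts of sets, maps and finite sequences are called \emph{internal}. The symbols $\N$ and $\Z$ keep their ordinary meaning. Since $\mu/m\to\infty$, the union
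\[
G=\bigcup_{j\in\N}A^j
\]
is a group, whose operations are internal on each $A^j$. Since $m\to\infty$, we have $B_1^h\subset A$ for every $h\in\N$.

A set $X\subset G$ is \emph{locally internal} if $X\cap A^j$ is internal for every $j\in\N$. We shall use three principles.
\begin{itemize}
\item[(I)] Let $X$ be a locally internal subgroup and let $(x_i)_{0\leq i\leq T}$ be an internal sequence contained in some $A^j$. If $x_0\in X$ and $x_i^{-1}x_{i+1}\in X$ for all $i<T$, then $x_T\in X$.
\item[(II)] If an internal set is covered by countably many internal sets, it is covered by finitely many of them.
\item[(III)] Let $\Gamma$ be an ultraproduct of groups and let $\varphi\colon B_1\to\Gamma$ be an internal map with $\varphi(x)\varphi(y)=\varphi(xy)$ whenever $x,y,xy\in B_1$. Then $\varphi\equiv1$.
\end{itemize}
For (I), the set of indices $i$ with $x_i\notin X$ is internal, so it would have a least element if it were non-empty. Principle (II) is the countable saturation of ultraproducts. Principle (III) is Lemma~\ref{mono} applied in almost every factor, since $ss'\sim_2s''$ implies $[s][s']=[s'']$.

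Applying (I) to the partial products of a word, we see that a locally internal subgroup containing $B_1$ contains $A$, and so equals $G$. Likewise, one containing $H$ and $g_1,\dots,g_r$ contains $P$.

\begin{lem}\label{nil}
The set $P$ generates $G$. Moreover, there are locally internal normal subgroups $H=Z_0\subset Z_1\subset\dots\subset Z_c=G$ such that $Z_{h+1}/Z_h$ is the centre of $G/Z_h$.
\end{lem}

\begin{proof}
Let $G_0=\bigcup_{h\in\N}(P\cup P^{-1})^h$ be the subgroup generated by $P$. If $x_1,\dots,x_e\in A^j$ lie in distinct left cosets of $G_0$, the sets $x_iP$ are disjoint subsets of $A^{j+4}$. In almost every factor $\#A^{j+4}\leq K^{j+3}\#A$, whence $e\leq C_KK^{j+3}$. So $A^j$ meets only finitely many cosets $x_iG_0$. By (II), there is $h\in\N$ such that the sets $x_i(P\cup P^{-1})^h$ cover $A^j$. Thus each $A^j\cap x_iG_0=A^j\cap x_i(P\cup P^{-1})^h$ is internal, and $G_0$ is locally internal.

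We now argue as in the proof of \cite[Theorem 1.13]{bgt}. The sets of cosets $B_1^hG_0/G_0$, $h\in\N$, increase and are contained in the finite set $AG_0/G_0$. Hence one of them is invariant under left multiplication by $B_1$. This gives a map from $B_1$ to a finite symmetric group, which is internal because $G_0$ is locally internal. By (III) it is trivial. In particular $B_1\subset G_0$, and therefore $G_0=G$.

It follows that a locally internal subgroup containing $H$ and $g_1,\dots,g_r$ equals $G$. This applies to the normalizer of $H$, so $Z_0=H$ is normal. Given a locally internal normal subgroup $Z_h\supset H$, define the locally internal set
\[
Z_{h+1}=\{x\in G\mid [x,g_l]\in Z_h\ \text{ for }l=1,\dots,r\}.
\]
If $x\in Z_{h+1}$, the elements commuting with $x$ modulo $Z_h$ form a locally internal subgroup containing $H$ and all the $g_l$, which must be $G$. So $Z_{h+1}$ is the inverse image of the centre of $G/Z_h$, and the construction can be iterated. Finally, Theorem~\ref{bgt}(i) gives $g_l\in Z_c$ for all $l$, whence $Z_c=G$.
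\end{proof}

Simple connectivity says that each generator is a consequence of the relations of length three, but a derivation may pass through very long words. The next lemma shows that, in an abelian quotient, the derivation can be reordered so as to stay in a bounded set.

\begin{lem}\label{abel}
Let $Z\supset H$ be a locally internal normal subgroup such that $G/Z$ is abelian. Then $Z=G$.
\end{lem}

\begin{proof}
If $r=0$ then $G=H$, so let $r\geq1$. For $\nu\in{}^*\Z^r$ put $\|\nu\|=\max_l|\nu_l|/Q_l$, and set
\[
V_j=\{\nu\mid\|\nu\|\leq j\},\qquad V=\bigcup_{j\in\N}V_j .
\]
If $\nu\in V$, write $\nu_l=h_lQ_l+\nu_l'$ with $h_l\in\Z$ and $0\leq\nu_l'<Q_l$. By Theorem~\ref{bgt}(ii) we can define
\[
g_l^{\nu_l}=\big(g_l^{Q_l}\big)^{h_l}g_l^{\nu_l'},\qquad \pi(\nu)=g_1^{\nu_1}\cdots g_r^{\nu_r}\in G .
\]
On each $V_j$ the map $\pi$ is internal and takes its values in a fixed power of $A$. Since $G/Z$ is abelian, $\pi(\nu+e_l)\equiv\pi(\nu)g_l$ modulo $Z$, where $e_l$ is the $l$-th coordinate vector.

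Given $\nu,\nu'\in V$, let $(\xi_i)$ be an internal lattice path from $0$ to $\nu'$, monotone in each coordinate. Applying (I) to $\pi(\nu+\xi_i)^{-1}\pi(\nu)\pi(\xi_i)$, we get $\pi(\nu+\nu')\equiv\pi(\nu)\pi(\nu')$. In the same way, each word $w$ as in Theorem~\ref{bgt}(ii) is congruent to the value of $\pi$ at its vector of exponent sums. As $P$ generates $G$, the map $\pi$ induces a surjective homomorphism $V\to G/Z$.

The internal sets $B_1\cap\pi(V_j)Z$ thus cover $B_1$. By (II), there are $j\in\N$ and an internal map $\theta\colon B_1\to V_j$ with $\pi(\theta(x))\equiv x$ for all $x\in B_1$. The set
\[
Y=\big\{\pm\big(\theta(x)+\theta(y)-\theta(xy)\big)\ \big|\ x,y,xy\in B_1\big\}\subset V_{3j}
\]
is internal, and $\pi(Y)\subset Z$. Let $\Lambda$ be the ultraproduct of the subgroups of $\Z^r$ generated by the factors of $Y$. Then ${}^*\Z^r/\Lambda$ is an ultraproduct of groups, and (III) applies to $\theta$ modulo $\Lambda$. Hence, for each $x\in B_1$, there is an internal sequence $(y_i)$ in $Y$ with
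\[
\theta(x)=y_1+\dots+y_T .
\]
In each factor, apply Lemma~\ref{steinitz} with the norm $\|\cdot\|/(3j)$ to $y_1,\dots,y_T,-\theta(x)$, and then delete the term $-\theta(x)$. After this reordering, all the sums $y_1+\dots+y_i$ lie in $V_{3jr+j}$. So (I) applies to the sequence $\pi(y_1+\dots+y_i)$, $0\leq i\leq T$, and gives $\pi(\theta(x))\in Z$. We have proved that $B_1\subset Z$, and consequently $Z=G$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{key}]
Consider the subgroups in Lemma~\ref{nil}. If $Z_{h+1}=G$, then $G/Z_h$ is abelian, and Lemma~\ref{abel} gives $Z_h=G$. Descending from $Z_c=G$, we obtain $H=G$. But $H$ is an ultraproduct of finite groups, so (III) applies to the inclusion $B_1\subset H$ and shows that $B_1=\{1\}$. This means that, in almost every term of our sequence, $s\sim_R1$ for all $s\in S$. Since $R\leq\kappa^\eps$, these terms are not counterexamples, which is absurd.
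\end{proof}

\section{Geodesics of a Domain}\label{s4}

We now pass from single loops to families of any dimension. For closed Riemannian manifolds the next result is, in substance, due to Nabutovsky and Rotman \cite{nr}. We give a proof by partitions of unity which covers our setting.

\begin{prop}\label{families}
Let $R\geq1$ and assume that $s\sim_R1$ for every $s\in S$. Then each continuous map from a finite simplicial complex $\Sigma$ of dimension at most $i$ to $\Omega(p,q)$ is homotopic to a map with values in $\Omega^{4\lambda(i+1)R}(p,q)$.
\end{prop}

\begin{proof}
After a homotopy, we may assume that the map is $z\mapsto f_z$ with $|f_z|=1$ for all $z\in\Sigma$.

\smallskip\noindent
{\em First step.} We claim that each $z_0\in\Sigma$ has a neighborhood $U$ carrying a continuous family $\omega(z,u)$, $(z,u)\in U\times[0,1]$, of two-way paths of duration $2\lambda R$ from $p$ to $f_z(u)$.

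Take a fine partition of $[0,1]$. Consider one of its intervals, and let $x,y$ be the images of the endpoints under $f_{z_0}$. Let $e$ be the short geodesic from $x$ to $y$, run at speed $1/\lambda$. Then $s=\sigma_xe\bar\sigma_y$ belongs to $S$, and so
\[
\sigma_xe\ \sim_{R+1/4}\ s\sigma_y\ \sim_{R+1/4}\ \sigma_y .
\]
As $u$ runs through the first half of the interval, prolong $\sigma_x$ along $e$. On the second half, follow the above homotopy from $\sigma_xe$ to $\sigma_y$. Doing this on every interval, we get a continuous family $\omega_0(u)$, $u\in[0,1]$, of admissible paths issuing from $p$, of duration at most $R+\frac14$.

If the partition is fine enough and $U$ is small, the distance from the endpoint of $\omega_0(u)$ to $f_z(u)$ is at most $\eta$ for all $z\in U$ and all $u$. Append the unit speed short geodesic between these points, and then a constant path, so as to reach duration $2R$. Slowing down by the factor $\lambda$, we obtain $\omega(z,u)$.

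\smallskip\noindent
{\em Second step.} The open stars of a fine subdivision of $\Sigma$ form a cover $U_1,\dots,U_m$ of multiplicity at most $i+1$, such that each $U_h$ carries a family $\omega_h$ as above. Choose a partition of unity $(t_h)$ and continuous functions $\tau_h\colon\Sigma\to[0,1]$, with supports in $U_h$, such that $\tau_h=1$ on the support of $t_h$. Put $u_0=0$ and $u_h=t_1+\dots+t_h$.

For $z\in U_h$, let $\zeta_h(z,u)$ be the terminal arc of $\omega_h(z,u)$ of duration $2\lambda R\,\tau_h(z)$. For $z\notin U_h$, let it be the path of duration zero at $f_z(u)$. This is a continuous family on $\Sigma\times[0,1]$. For fixed $z$, the paths $\zeta_h(z,u)$ with $u\in[u_{h-1}(z),u_h(z)]$ have the same initial point. Indeed, either this interval is a single point, or $\tau_h(z)=1$ and they all start at $p$. We can thus define
\[
\tilde f_z=\prod_{h=1}^m\ \overline{\zeta_h(z,u_{h-1}(z))}\ \,\zeta_h(z,u_h(z)).
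\]
The $h$-th factor goes from $f_z(u_{h-1}(z))$ to $f_z(u_h(z))$. So $\tilde f_z$ is an admissible path from $p$ to $q$, depending continuously on $z$, and
\[
|\tilde f_z|=4\lambda R\sum_h\tau_h(z)\leq4\lambda(i+1)R .
\]
To construct a homotopy from $\tilde f$ to $f$, replace the $h$-th factor by
\[
f_z|_{[u_{h-1}(z),u]}\ \,\overline{\zeta_h(z,u)}\ \,\zeta_h(z,u_h(z)),
\qquad u=u_{h-1}(z)+\vartheta\,t_h(z),
\]
and let $\vartheta$ grow from $0$ to $1$. At the end we have $f_z$ with some paths of the form $\bar\zeta\zeta$ inserted. These are retracted along themselves, continuously in $z$.
\end{proof}

For the corollaries we also need a bound on Betti numbers which is uniform in each dimension.

\begin{lem}\label{betti}
Let $r$ be an integer with $1\leq r\leq\varrho$. There exists $\delta=\delta(n,r)>0$ such that, with rational coefficients, $\beta(x)\geq\delta x^r$ for all $x\geq1$.
\end{lem}

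\begin{proof}
We recall two facts. First, by the Milnor--Moore and Poincar\'e--Birkhoff--Witt theorems, $H_*(\Omega D;\Q)$ is isomorphic, as a graded vector space, to the free graded commutative algebra on $\pi_{*+1}(D)\otimes\Q$ \cite[\S21]{fht}. Second, for a simply connected finite complex of dimension at most $n$, the groups $\pi_i\otimes\Q$ vanish for $i\geq2n$ in the elliptic case, while in the hyperbolic case they do not all vanish for any $n$ consecutive values of $i\geq2$ \cite[Theorem 33.3]{fht}.

In the elliptic case the algebra has $r$ generators of even degree at most $2n$. The monomials in them with all exponents at most $x/(2nr)$ show that $\beta(x)\geq(x/(2nr))^r$. In the hyperbolic case it has generators $y_1,y_2,\dots$ of distinct degrees, with $\deg y_h\leq hn$. The $2^h$ square-free monomials in $y_1,\dots,y_h$ have degree at most $nh^2$. Hence $\beta(x)\geq2^{\lfloor\sqrt{x/n}\rfloor}$, which suffices.
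\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{dich}]
Assume that (a) fails, and put $\kappa=kd=k/(4\lambda)$. If $k\geq16\lambda^2$, then $N_0(\kappa)\leq k^a\leq\kappa^{2a}$. For $k$ large in terms of $a,\eps,\lambda$, Proposition~\ref{key}, applied with $2a$ and $\eps/2$, shows that the hypothesis of Proposition~\ref{families} holds with $R=\kappa^{\eps/2}$. By \eqref{norm}, again for large $k$,
\[
4\lambda(i+1)R=16\lambda^2(i+1)\kappa^{\eps/2}d\leq(i+1)k^\eps d .
\]
Thus every family of dimension at most $i$ is homotopic to one in $\Omega^{(i+1)k^\eps d}(p,q)$, and (b) holds.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
We may assume that $N(kd)\leq k^a$. Put $i=\lfloor k^{1-\eps}\rfloor$, and take $k\geq k_2(a,\eps/2,\lambda)$ so large that $(i+1)k^{\eps/2}\leq k$. Each homology class of $\Omega(p,q)$ of degree at most $i$ comes from a finite complex of dimension at most $i$. By the previous proof, with $\eps/2$ in place of $\eps$, it therefore comes from $\Omega^{kd}(p,q)$. Lemma~\ref{morse}(ii) gives $N(kd)\geq\beta(k^{1-\eps})$.
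\end{proof}

\begin{proof}[\bf Proof of Corollaries~\ref{lengths} and \ref{onescale}]
Given $0<b<\varrho$, set $r=\lfloor b\rfloor+1\leq\varrho$, and choose $\eps\in\,]0,1[$, depending only on $b$, with $(1-\eps)r>b$. By Theorem~\ref{main} with $a=b$ and by Lemma~\ref{betti},
\[
N(kd)\geq\min\big\{k^b,\ \delta k^{(1-\eps)r}\big\}=k^b
\]
for all $k\geq C$, where $C=C(n,b,\lambda)\geq1$. Taking $k=Cj^{1/b}$ we get $N(kd)\geq j$, that is, $\ell_j\leq Cj^{1/b}d$. This is Corollary~\ref{lengths}.

For Corollary~\ref{onescale}, fix $b$ with $a<b<\lfloor a\rfloor+1$ and put $k_1=C(n,b,\lambda)+1$. If we had $\varrho>a$, then $\varrho>b$, and so $N(kd)\geq k^b>k^a$ for every $k\geq k_1$. Hence $\varrho\leq a$, and in particular $D$ is rationally elliptic.
\end{proof}

\end{document}
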